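\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\qed}{\hfill $\Box$\par\medskip}
\newcommand{\remarks}{\noindent{\bf Remarks: }}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cL}{{\cal L}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{Defi}{Definition}

\title{\bf Classifying the complexity of approximate counting for constraint satisfaction problems and spin systems. Undecidability results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{{\bf Keywords:} approximate counting, partition function, dichotomy, computability.}

\begin{abstract}
We study the number of solutions of a constraint satisfaction problem and the partition function of a spin system. For exact evaluation of these quantities, dichotomy theorems separate the easy models from the hard ones, and an algorithm tells on which side a given model lies. We show that approximate evaluation admits no such effective classification unless ${\rm RP}={\rm NP}$. From any counter machine we construct a finite constraint language whose counting problem has a deterministic fully polynomial approximation scheme if the machine runs forever, and is NP-hard to approximate within an exponential factor if it halts. We then prove the same alternative for spin systems given by one strictly positive symmetric matrix, and for $H$-colorings of graphs of bounded degree. In particular, the tree uniqueness criterion for antiferromagnetic two-spin systems has no computable counterpart for general spin systems.
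\end{abstract}

\section{Introduction}

The models in this paper assign values from a finite set to the vertices of a graph. Each edge restricts or weights the pair of values at its ends, and the quantity of interest is the total weight of all assignments. The local rule is fixed and the graph is the input. Examples include the numbers of independent sets and of proper colorings, and the partition functions of the Ising and Potts models.

The complexity of exact evaluation is well understood. Dyer and Greenhill \cite{DG} proved that counting homomorphisms into a fixed graph $H$, also called $H$-colorings, is either solvable in polynomial time or \#P-hard. Bulatov and Grohe \cite{BG} extended this dichotomy to nonnegative symmetric matrices, and Bulatov \cite{Bul} obtained one for all counting constraint satisfaction problems (\#CSP). Dyer and Richerby \cite{DR} then showed that the \#CSP dichotomy is decidable.

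The corresponding program for approximate evaluation goes back to Dyer, Goldberg, Greenhill and Jerrum \cite{DGGJ}. Classifications were obtained for Boolean relations by Dyer, Goldberg and Jerrum \cite{DGJ}, for languages containing all unary weights by Chen et al.\ \cite{Chen}, and for list $H$-colorings by Galanis, Goldberg and Jerrum \cite{GGJlist}. On graphs of bounded degree, the boundary of approximability for antiferromagnetic two-spin systems is the uniqueness threshold on regular trees; see Weitz \cite{Weitz}, Sly \cite{Sly}, Li, Lu and Yin \cite{LLY}, and Sly and Sun \cite{SS}. Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV} proved hardness results of this type for antiferromagnetic systems with more spins. The classification has remained open both for general constraint languages and for general spin systems. Our purpose is to show that in both settings it cannot be carried out effectively.

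\section{Our results}

Gamarnik \cite{Gam} proved that no algorithm can compare a stationary probability of a constrained random walk with a given rational number, even when the walk is known to be stable. His idea is to run a counter machine inside a Markov chain and to interrupt it by independent coin flips. The interruptions keep the chain under control whatever the machine does. A certain expectation has a known value if the machine runs forever, and deviates from it by an amount of order $p^T$ if the machine halts after $T$ steps.

We convert such a deviation into a change of computational complexity. Our model has two competing parts. The first has an explicit partition function. The second contains the interrupted machine together with an NP-hard problem. If the machine runs forever, the second part is negligible except on inputs simple enough to be evaluated exactly. If it halts, repeating the halting computation amplifies the deviation until the second part dominates. It follows that, unless ${\rm RP}={\rm NP}$, it is undecidable whether a given \#CSP can be approximated in polynomial time (Theorem \ref{csp}).

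That construction uses hard constraints and several directed relations. We next show that neither is needed: the same conclusion holds for one \emph{strictly positive symmetric} matrix on simple graphs (Theorem \ref{spin}). The two parts now interact, and the advantage of a halting machine must be bounded below by a computable constant. We obtain such a bound from the theorem of Bowen, Chapman, Lubotzky and Vidick on subgroup tests \cite{BCLV,BCV}. Finally we remove the weights and obtain the result for $H$-colorings of bounded degree graphs (Theorem \ref{hcol}).

We are not aware of an earlier undecidability result for these classification problems. The closest work we know is that of Larrauri \cite{Lar} on the applicability of particular algorithms to promise constraint satisfaction problems. That one component of a model can mask the hardness of another is a familiar obstacle in the study of $H$-colorings; see Kelk \cite{Kelk} and \cite{GGJ}. Other borrowed devices are credited where they are used.

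Section \ref{defs} defines the models and collects two estimates from the cluster expansion. Section \ref{machines} states the undecidable problems from which we reduce. Constraint satisfaction problems are treated in Section \ref{seccsp}, spin systems in Section \ref{secspin}, and $H$-colorings in Section \ref{sechcol}. Section \ref{concl} lists some remaining questions.

\section{Partition functions. Approximation schemes and the cluster expansion}\label{defs}

A \emph{constraint language} $\Gamma$ is a finite set of relations on a finite domain. An instance of $\#{\rm CSP}(\Gamma)$ consists of variables and constraints, each applying a relation of $\Gamma$ to a tuple of variables. The task is to count the assignments that satisfy all constraints.

A \emph{weighted model} consists of a finite set $D$ of spins, positive rational weights $\nu(i)$, $i\in D$, and finitely many nonnegative rational $D\times D$ matrices $A_a$. Its input is a directed multigraph $G=(V,E)$, possibly with loops, in which each arc $e$ carries an index $a(e)$. The partition function is
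\[
Z(G)=\sum_{\sigma:V\to D}\ \prod_{v\in V}\nu(\sigma_v)\prod_{e=(u,v)\in E}A_{a(e)}(\sigma_u,\sigma_v).
\]
Rescaling $\nu$ or a matrix changes $Z(G)$ by a known factor, and a spin of integer weight can be replaced by that many copies of weight one. So every model can be \emph{normalized} to have $\nu\equiv1$ and integer matrices.

A \emph{spin system} has a single symmetric matrix $A$, and its inputs are simple undirected graphs. When $\nu\equiv1$ we write $Z_A(G)$. If $A$ is the adjacency matrix of a graph $H$, then $Z_A(G)=\hom(G,H)$ is the number of $H$-colorings of $G$.

\begin{Defi}
An FPTAS for $Z$ is a deterministic algorithm which, given $G$ and $\epsilon\in(0,1)$, returns a number between $e^{-\epsilon}Z(G)$ and $e^{\epsilon}Z(G)$ in time polynomial in the size of $G$ and in $1/\epsilon$. An FPRAS is a randomized algorithm which does so with probability at least $3/4$.
\end{Defi}

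For $U\subset V$ let $\vol U=\sum_{v\in U}\deg v$, and let $\partial U$ be the set of edges with exactly one end in $U$. The closed neighborhood of $v$ is $N[v]$. The next proposition is standard. Its second part is the method of Helmuth, Perkins and Regts \cite{HPR}, with size measured by total degree as in \cite{GGS}.

\begin{prop}\label{cluster}
Let $G=(V,E)$ be a simple graph.
\begin{enumerate}
\item Suppose all degrees are at most $\Delta$. Let $y(E')$, $E'\subset E$, be complex numbers which are multiplicative over the connected components of $E'$, with $y(\emptyset)=1$ and $|y(E')|\le(15\Delta^2)^{-|E'|}$. Then $Y=\sum_{E'}y(E')$ is nonzero and has a logarithm, analytic in the weights, with $|\log Y|\le|V|$.
\item Suppose $G$ has no isolated vertices. Let $w(U)$, $U\subset V$, be rational numbers which are multiplicative over the components of $G[U]$, with $w(\emptyset)=1$ and $|w(U)|\le40^{-\vol U}$. Suppose $w(U)$ is computable in time $e^{O(\vol U)}|V|^{O(1)}$. Then $\sum_Uw(U)$ is positive and has an FPTAS.
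\end{enumerate}
\end{prop}

\noindent{\bf Proof:} We use the criterion of Koteck\'y and Preiss \cite{KP}, in the form of \cite[Theorem 5.4]{FV}. Consider finitely many polymers $\gamma$, with complex weights $w(\gamma)$ and a symmetric reflexive incompatibility relation $\not\sim$. Suppose that numbers $a(\gamma)>0$ satisfy
\[
\sum_{\gamma'\not\sim\gamma}|w(\gamma')|e^{a(\gamma')}\le a(\gamma)\qquad\text{for all }\gamma .
\]
Then the sum $Y$ of $\prod w(\gamma)$ over compatible families is nonzero, and $|\log Y|\le\sum_\gamma|w(\gamma)|e^{a(\gamma)}$. Here $\log Y$ is an absolutely convergent sum over clusters, that is, multisets of polymers connected under $\not\sim$. Each cluster contributes the product of its weights times a coefficient that depends only on the cluster.

For part 1, the polymers are connected edge sets, incompatible when they share a vertex, and $a$ is the number of vertices. At most $\Delta^{2k}$ polymers with $k$ edges contain a given vertex, since each is traced by a walk of length $2k$. The claim follows from $\sum_{k\ge1}(e^2/15)^k<1$.

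For part 2, the polymers are connected vertex sets, incompatible when at distance at most one, and $a=\vol$. At most $2^k$ polymers of volume $k$ contain a given vertex: explore the set from that vertex, recording for each edge at each explored vertex whether its other end belongs to the set. At most $2\vol\gamma$ vertices lie within distance one of $\gamma$, and $\sum_{k\ge1}(e/10)^k<1/2$. Hence $Y(z)=\sum_Uw(U)z^{\vol U}$ satisfies $|\log Y(z)|\le|V|$ for $|z|\le2$.

By Cauchy's estimate it suffices to compute the Taylor series of $\log Y$ up to order $j=O(\log(|V|/\epsilon))$. The union of a contributing cluster is a connected set $U$ of volume at most $j$, and these sets can be listed by the exploration above. The clusters with union exactly $U$ contribute $\sum_{U'\subset U}(-1)^{|U\setminus U'|}\log Y_{U'}(z)$, where $Y_{U'}$ is the sum restricted to subsets of $U'$. The first $j$ coefficients of this expression are computable in time $e^{O(j)}|V|^{O(1)}$. \qed

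\section{Counter Machines, Subgroup Tests and Undecidability}\label{machines}

A counter machine $\cM$ has two nonnegative integer counters $c_1,c_2$ and finitely many states, including an initial state $s_0$ and a halting state $s_*\ne s_0$. Each state other than $s_*$ carries an instruction of one of two forms:
\begin{itemize}
\item increase $c_i$ by one and go to $s'$;
\item if $c_i=0$ go to $s'$, and otherwise decrease $c_i$ by one and go to $s''$.
\end{itemize}
The machine \emph{halts} if it reaches $s_*$ when started in $s_0$ with both counters zero.

\begin{theorem}[Minsky \cite{Min}]\label{minsky}
The set of halting counter machines is undecidable. Its complement is therefore not recursively enumerable.
\end{theorem}

Section \ref{seccsp} needs nothing more. In Section \ref{secspin} we use a form of the halting problem that tolerates a fraction of errors. A \emph{test} consists of a finite set $S$, a finite subset $K$ of the free group on $S$, and a family ${\cal D}$ of subsets of $K$. When the free group acts on a set $X$, a point $x\in X$ \emph{passes} if $\{w\in K:wx=x\}\in{\cal D}$.

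\begin{theorem}[Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}]\label{tests}
Given $\cM$, one can compute a test and a rational $\lambda\in(0,1)$ with the following properties. If $\cM$ halts, there is an action on a finite nonempty set in which all points pass. If $\cM$ does not halt, then in every action on a finite set $X$ at least $\lambda|X|$ points fail.
\end{theorem}

This is the composition of the reduction from halting to tailored games in \cite{BCV}, which strengthens ${\rm MIP}^*={\rm RE}$ \cite{JNVWY}, with the reduction from these games to subgroup tests in \cite[Main Theorem II]{BCLV}. In those papers a point faces a random challenge from a finite list. Requiring it to pass all challenges gives the form above.

\section{Counting constraint satisfaction problems. The undecidability result}\label{seccsp}

We first describe the construction informally. An input graph whose arcs carry instructions is read as a proposed computation. Along directed paths and cycles the explicit part of the model has weight one, and the machine part has bounded weight unless a halting computation exists. Each branching of the input, and each use of a coloring constraint, gives the explicit part a large additional factor.

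\begin{theorem}\label{csp}
Given a counter machine $\cM$, one can compute a constraint language $\Gamma$ of binary relations with the following properties.
\begin{enumerate}
\item If $\cM$ does not halt, then $\#{\rm CSP}(\Gamma)$ has an FPTAS.
\item If $\cM$ halts, then for some $c>1$ it is NP-hard to approximate $\#{\rm CSP}(\Gamma)$ within a factor $c^n$ on instances with $n$ variables, even if each variable occurs at most six times.
\end{enumerate}
\end{theorem}

\remarks

1. Suppose ${\rm RP}\ne{\rm NP}$. By Theorem \ref{minsky}, the languages admitting an FPRAS do not form a decidable set, or even a recursively enumerable one. The same holds for an FPTAS. NP-hardness of approximation is undecidable as well.

2. The assumption in the first remark is necessary. If ${\rm RP}={\rm NP}$, then every problem in \#P has an FPRAS; see \cite{DGGJ}.

\medskip\noindent{\it Proof of Theorem \ref{csp}:} The machine enters through the following proposition. For a word $w=a_1\cdots a_t$ we write $P_w=P_{a_1}\cdots P_{a_t}$.

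\begin{prop}\label{matrices}
Given $\cM$, one can compute a finite alphabet $\Sigma$ and rational $q\times q$ matrices $P_a$, $a\in\Sigma$, with entries in $(0,1]$, such that:
\begin{enumerate}
\item If $\cM$ does not halt, all row sums of all products $P_w$ are at most $2$.
\item If $\cM$ halts, there are a nonempty word $w$ and $\delta>0$ with $\tr(P_w^t)=(1+\delta)^t$ for all $t\ge1$.
\end{enumerate}
\end{prop}

Let us derive the theorem from it. Put $\Lambda=(4q^2)^6$. We define a weighted model on $D=D_1\sqcup D_2$, with one matrix for each letter of $\Sigma$ and one further matrix $A_{\ne}$. All entries between $D_1$ and $D_2$ are zero.

Let $D_1=\{0,\Lambda\}^2$. The weight of $(X,Y)\in D_1$ is its probability when $X$ and $Y$ are independent and each equals $\Lambda$ with probability $1/\Lambda$. On $D_1$ set
\[
A_a((X,Y),(X',Y'))=XY'\quad(a\in\Sigma),\qquad A_{\ne}\equiv\Lambda .
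\]
Let $D_2=\{1,\ldots,q\}\times\{1,2,3\}$, with all weights equal to $1/3$. On $D_2$ set
\[
A_a((i,r),(j,r'))=P_a(i,j),\qquad A_{\ne}((i,r),(j,r'))={\bf 1}\{r\ne r'\}.
\]
For connected $G$ we have $Z=Z_1+Z_2$, where $Z_i$ uses only the spins in $D_i$. Let $d_v^+$ and $d_v^-$ count the letter arcs leaving and entering $v$, and let $d_v^{\ne}$ count the ends of $\ne$-arcs at $v$. Since $E[X^d]=\Lambda^{(d-1)_+}$,
\begin{equation}\label{z1}
Z_1(G)=\prod_v\Lambda^{x_v},\qquad x_v=(d^+_v-1)_++(d^-_v-1)_++d_v^{\ne}/2 .
\end{equation}
Call $v$ \emph{irregular} if $x_v>0$, and let $k$ be the sum of the degrees of the irregular vertices. An irregular vertex has $x_v\ge1/2$, so $\deg v\le2+2x_v\le6x_v$. Hence $Z_1\ge(4q^2)^k$.

Suppose $\cM$ does not halt. If $k=0$, then $G$ is a directed path or cycle and $Z_2\le2q$. If $k>0$, the regular vertices form at most $k$ directed paths, attached to irregular vertices only by an arc entering the first vertex or leaving the last. To bound $Z_2$, drop the $\ne$-constraints and sum out the colors $r$. Fix the first coordinates of the spins at the irregular vertices, in at most $q^k$ ways. Each path, with its attaching arcs, contributes at most the sum of all entries of some $P_w$, which is at most $2q$. Each remaining arc contributes at most one. In both cases,
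\[
Z_2\le 2q\,(2q^2)^k\le 2q\,2^{-k}Z_1 .
\]
If $2q2^{-k}\le\epsilon$, we output $Z_1$, computed from (\ref{z1}). Otherwise $k<\log_2(2q/\epsilon)$ and we compute $Z_2$ exactly, by listing the at most $(3q)^k$ assignments to the irregular vertices and multiplying matrices along the paths or the cycle. This takes time polynomial in the size of $G$ and in $1/\epsilon$. For disconnected $G$ we treat each component with accuracy $\epsilon/|V|$. Thus $Z$ has an FPTAS.

Suppose $\cM$ halts. It is NP-hard to decide whether a connected graph $F$ of maximum degree four is 3-colorable \cite{GJS}. Turn the edges of $F$ into $\ne$-arcs, and attach at one vertex of $F$ a directed cycle spelling $w^t$. If $F$ has $n$ vertices and $\chi$ proper 3-colorings, the resulting graph has
\[
Z_1=\Lambda^{|E(F)|},\qquad Z_2=(1+\delta)^t\,3^{-n}\chi .
\]
Choose $t=O(n)$ with $(1+\delta)^t\ge12^n\Lambda^{2n}$. Then $Z=Z_1$ if $\chi=0$, and $Z>4^nZ_1$ otherwise. The graph has $O(n)$ vertices and maximum degree at most six. So approximating $Z$ within some exponential factor is NP-hard.

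It remains to replace weights by relations, which we do in the manner of \cite{BDGJJR}. Normalize the model. Add to its domain the tuples $\xi=(a,i,j,l)$ with $1\le l\le A_a(i,j)$. For each index $a$, let $\Gamma$ contain the relations $R_a^-=\{(\xi,i)\}$ and $R_a^+=\{(\xi,j)\}$, where $\xi$ ranges over the tuples starting with $a$. Replacing each arc $(u,v)$ of index $a$ by a new variable $e$ and the constraints $R_a^-(e,u)$, $R_a^+(e,v)$ gives an instance with exactly $Z(G)$ solutions. This proves part 2.

Conversely, take any instance of $\#{\rm CSP}(\Gamma)$. Unused variables contribute a known factor. There are no solutions if some variable occurs both in a first and in a second position, or in first positions with two different indices $a$. Otherwise consider a variable $e$ occurring in a first position. Its $R_a^-$-partners must take equal values, so we identify them. If it has none, we add a fresh one, whose value is determined by that of $e$. We do the same for $R_a^+$. These operations preserve the number of solutions and turn every such $e$ into an arc. The count is therefore $Z(G)$ for a graph $G$ found in polynomial time, which proves part 1. \qed

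\noindent{\it Proof of Proposition \ref{matrices}:} We first describe the machine as a walk in $\mathbb Z^3$ steered by a finite directed control graph. Each arc either adds a vector $\zeta\in\{-1,0,1\}^3$ to $(c_1,c_2,c_3)$ or asserts that one coordinate is zero. Increments and the zero branches of instructions are single arcs. The branch that decreases $c_i$ is represented, using two new nodes, by the following sequence:
\[
\begin{gathered}
\text{an arc adding }-e_i,\quad\text{a loop adding }e_3-e_i,\quad\text{an arc asserting }c_i=0,\\
\text{a loop adding }e_i-e_3,\quad\text{an arc asserting }c_3=0 .
\end{gathered}
\]
If $c_3=0$ on entry, both assertions can be met exactly when $c_i\ge1$, and the net effect is then to decrease $c_i$ by one. For a path starting at $s_0$ with zero counters, let $\psi$ be the sum of the squares of the coordinates asserted to be zero, each taken at the time of the assertion. Then $\cM$ halts if and only if some path from $s_0$ to $s_*$ has $\psi=0$.

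Along each arc the vector $(1,c_1,c_2,c_3,c_1^2,c_2^2,c_3^2,\psi)$ changes linearly, with integer coefficients of absolute value at most two. Take one block of eight coordinates for each node, $N$ coordinates in all. For an arc $a$, let the matrix $B_a$ act on row vectors by sending the block of its tail to the block of its head through this linear map, and all other blocks to zero. Let $x$ be the row vector with $(1,0,\ldots,0)$ in block $s_0$, and $y$ the column vector with $(1,0,\ldots,0,-1)$ in block $s_*$, both zero elsewhere. Then $xB_wy=1-\psi$ if $w$ is a path from $s_0$ to $s_*$, and $xB_wy=0$ otherwise. So $xB_wy\le0$ for all $w$ if $\cM$ does not halt, and $xB_wy=1$ for some $w$ if it does.

Now we add the random interruptions. Put $p=1/(4N)$. On the $q=2N$ states $(\sigma,i)$, $\sigma=\pm1$, define
\[
P_a((\sigma,i),(\sigma',j))=\frac1{2N}+\frac p2\,\sigma\sigma'B_a(i,j),\qquad
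\pi(\sigma,i)=\frac1{2N}+\frac p2\,\sigma x_i,\qquad h(\sigma,i)=1+p\,\sigma y_i .
\]
This way of storing signed matrices in stochastic ones goes back to Turakainen \cite{Tur}. Each $P_a$ is stochastic with entries at least $1/(4N)$, so at each step the chain restarts from the uniform distribution with probability $1/2$. Also $\pi$ is a positive probability vector and $0<h\le5/4$. If a probability vector $\mu$ has signed part $z_i=\mu(+,i)-\mu(-,i)$, then $\mu P_a$ has signed part $pzB_a$, and $\mu h=1+pzy$. Hence
\begin{equation}\label{deviation}
\pi P_wh=1+p^{|w|+2}\,xB_wy .
\end{equation}
Finally, as in Blondel and Tsitsiklis \cite{BT}, add a letter $*$ with the rank one matrix $P_*=h\pi$. Its entries lie in $(0,1]$. A product containing $P_*$ has the form
\[
(P_{w_0}h)(\pi P_{w_1}h)\cdots(\pi P_{w_{m-1}}h)(\pi P_{w_m}),
\]
where the $w_i$ do not contain $*$. If $\cM$ does not halt, the scalar factors lie in $(0,1]$ by (\ref{deviation}), so the row sums are at most two. If $\cM$ halts, take $w$ with $xB_wy=1$. Then $\tr((P_wP_*)^t)=(1+p^{|w|+2})^t$. \qed

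\section{Spin systems without hard constraints. The undecidability result}\label{secspin}

The input is now an undirected graph with no letters on its edges, so the computation has to be read from its shape. We use degrees and triangles for this. The explicit part of the model consists of \emph{idle} spins. If the machine does not halt, every island of non-idle spins has exponentially small weight and Proposition \ref{cluster} applies. If it halts, certain graphs favor the non-idle spins, and attaching them to an instance of the maximum cut problem forces that instance to be solved.

\begin{theorem}\label{spin}
Given a counter machine $\cM$, one can compute a symmetric matrix $A$ with positive integer entries and an integer $\Delta$ with the following properties.
\begin{enumerate}
\item If $\cM$ does not halt, then $Z_A$ has an FPTAS on all simple graphs.
\item If $\cM$ halts, then it is NP-hard to approximate $Z_A(G)$ within a factor $3^{|V|}$ on simple graphs of maximum degree at most $\Delta$.
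\end{enumerate}
\end{theorem}

\remarks

1. Unless ${\rm RP}={\rm NP}$, approximability of spin systems is thus undecidable, with or without a given degree bound. In particular it is not characterized by first-order conditions over the reals that can be generated from the number of spins and $\Delta$, since these are decidable by Tarski's theorem. Uniqueness and linear stability of fixed points of the tree recursion are conditions of this kind.

2. Theorem \ref{csp} is not a special case, because instances of \#CSP may repeat a constraint.

\medskip\noindent{\it Proof of Theorem \ref{spin}:} For a simple graph whose vertices carry labels $\ell_v$, we consider scores of the form
\begin{equation}\label{score}
u_v=a(\ell_v)+\sum_{y:\,vy\in E}b(\ell_v,\ell_y)+\sum_{\{y,z\}:\ vyz\text{ a triangle}}c(\ell_v,\ell_y,\ell_z).
\end{equation}
Here $a,b,c$ are integer valued, $c$ is symmetric in its last two arguments, and $c$ vanishes unless its three arguments are distinct.

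\begin{prop}\label{scores}
Given $\cM$, one can compute a finite label set $\cL$, positive integers $\Delta$ and $C_0$, a map $d:\cL\to\{6,\ldots,\Delta\}$ and a score (\ref{score}) such that:
\begin{enumerate}
\item If $\cM$ does not halt, every labeled simple graph of maximum degree at most $\Delta$ satisfies
\[
\sum_vu_v\le-|V|+C_0\,|\{v:\deg v\ne d(\ell_v)\}| .
\]
\item If $\cM$ halts, there are arbitrarily large connected labeled simple graphs in which $\deg v=d(\ell_v)$ and $u_v=1$ for every $v$.
\end{enumerate}
\end{prop}

We postpone its proof and deduce the theorem in four steps.

\medskip\noindent{\it Step 1. An energy for labelings.}
Add to $\cL$ two \emph{cut} labels $\oplus,\ominus$, with $d(\oplus)=d(\ominus)=5$, and an \emph{idle} label $\circ$. Let $q_0=|\cL|+3$. A labeling of $G$ is \emph{tame} if all non-idle vertices have degree at most $\Delta$. For a tame labeling let $I$ be the set of idle vertices and $W$ the set of vertices with labels in $\cL$. With $u_v$ evaluated in $G[W]$, put
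\[
\phi'_v=\begin{cases}
u_v-C_0\,|\{\text{neighbors of $v$ with a cut label}\}|,&v\in W,\\
-1-|\{\text{neighbors of $v$ with label }\ell_v\}|,&\ell_v\in\{\oplus,\ominus\},
\end{cases}
\]
and
\[
\phi_v=\phi'_v-C(\deg_Gv-d(\ell_v))^2,\qquad \Phi=\sum_{v\notin I}\phi_v-P\,|\partial I| .
\]
The constants are as follows. Let $C_1$ be an integer bound on all possible values of $|\phi'_v|$. Set $C=2(\Delta+1)C_1+C_0$ and $C_2=C_1+C\Delta^2$, so that $|\phi_v|\le C_2$. Set $P=(\Delta+7)C_2$.

If $\cM$ does not halt, every tame labeling satisfies
\begin{equation}\label{negative}
\Phi\le-|V\setminus I| .
\end{equation}
To see this, apply Proposition \ref{scores} to $G[W]$. A vertex whose degree in $G[W]$ differs from $d(\ell_v)$ has the wrong degree in $G$, or a cut neighbor, or an idle neighbor. In each case $\Phi$ contains a penalty of at least $C_0$ for that vertex. Each cut vertex contributes at most $-1$.

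\medskip\noindent{\it Step 2. The matrix.}
Expand the squares and distribute the terms linear in the degree over the edges. This gives
\[
\Phi+C\sum_{v\notin I}(\deg v)^2=\sum_v\alpha(\ell_v)+\sum_{uv\in E}\beta(\ell_u,\ell_v)+\sum_{\text{triangles }xyz}\gamma(\ell_x,\ell_y,\ell_z)
\]
with symmetric integer functions $\alpha,\beta,\gamma$. We have $\alpha(\circ)=\beta(\circ,\circ)=0$, and $\gamma$ vanishes unless its arguments are three distinct labels of $\cL$.

By \cite{AK} there is an absolute rational constant $\epsilon_0>0$ such that approximating the maximum cut of a cubic graph on $n$ vertices within $\epsilon_0n$ is NP-hard. Put $L=(\Delta+2)(C_2+1)$, $C_3=(\Delta+1)^{2L}+2$ and $C_4=3(\Delta+2)$. Choose an integer $\Lambda$ with
\begin{equation}\label{lambda}
q_0C_4/\Lambda\le200^{-\Delta},\qquad(3q_0C_4)^{C_3}\le\Lambda^{\epsilon_0}.
\end{equation}

We produce the triangle terms from pair interactions by using many weak Ising models. Fix an unordered triple of labels on which $\gamma\ne0$. Define a symmetric function $J$ on pairs of labels to be $\tau$, $\tau$ and ${\rm sign}(\gamma)\tau$ on the three pairs of distinct labels in the triple, and zero otherwise. For a tame labeling and independent uniform signs $s_v$, let
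\[
Y(\tau)=E\prod_{uv\in E(G[W])}\bigl(1+J(\ell_u,\ell_v)s_us_v\bigr).
\]
Expanding the product gives the sum of $\prod J$ over edge sets in which all degrees are even. Since $G$ is simple, the terms of degree at most three in $\tau$ are $1+{\rm sign}(\gamma)T\tau^3$, where $T\le\Delta^2|W|$ counts the triangles carrying this triple. Let $\tau_0=1/(15\Delta^2)$. Part 1 of Proposition \ref{cluster} and Cauchy's estimate give
\[
|\log Y(\tau)-{\rm sign}(\gamma)T\tau^3|\le2|W|(\tau/\tau_0)^4\qquad(0<\tau\le\tau_0/2).
\]
Take $|\gamma|\lfloor\tau^{-3}\log\Lambda\rfloor$ independent copies of this model. The logarithm of the product of their factors $Y$ differs from $\gamma T\log\Lambda$ by at most
\[
|\gamma|\,|W|\,(\Delta^2\tau^3+2\tau\tau_0^{-4}\log\Lambda).
\]
Fix a rational $\tau$ for which these errors, summed over all triples, are at most $|W|$. Let $J_1,\ldots,J_m$ list all copies for all triples.

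The non-idle spins are the pairs $(\ell,s)$ with $\ell\ne\circ$ and $s\in\{\pm1\}^m$. They have weight $\nu=2^{-m}\Lambda^{\alpha(\ell)}$ and an auxiliary parameter $\rho=1$. The idle spins are $0,\ldots,\Delta+1$. They have label $\circ$ and
\[
\nu(j)=\Lambda^{-Cj^2},\quad\rho_j=\Lambda^{2Cj}\quad(j\le\Delta),\qquad
\nu(\Delta+1)=\Xi^{-\Delta},\quad\rho_{\Delta+1}=\Xi,
\]
where the integer $\Xi\ge1$ is chosen in Step 3. For spins $\sigma,\sigma'$ with labels $\ell,\ell'$ put
\[
A(\sigma,\sigma')=\rho_\sigma\rho_{\sigma'}\Lambda^{\beta(\ell,\ell')}\prod_{i=1}^m\bigl(1+J_i(\ell,\ell')s_is'_i\bigr),
\]
omitting the product if either spin is idle. This matrix is symmetric, rational and positive. We prove the two claims for this model; normalizing it gives the matrix of the theorem.

At a vertex of degree $k$, summing over the idle spins gives the factor $g(k)=\sum_j\nu(j)\rho_j^k$, whatever the neighboring spins are. For $k\le\Delta$ we have $\Lambda^{Ck^2}\le g(k)\le(\Delta+2)\Lambda^{Ck^2}$. Let $Z_1=\prod_vg(\deg v)$, and let $Z(G,\ell)$ be the total weight of the configurations with labeling $\ell$. The estimates above show that, for tame $\ell$,
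\begin{equation}\label{tropical}
C_4^{-|V\setminus I|}\Lambda^{\Phi}\le Z(G,\ell)/Z_1\le C_4^{|V\setminus I|}\Lambda^{\Phi}.
\end{equation}

\medskip\noindent{\it Step 3. The approximation scheme.}
Isolated vertices contribute a known factor, so we remove them. Let $w(U)$ be the total weight of the configurations whose non-idle set is $U$, divided by $Z_1$. Then $Z=Z_1\sum_Uw(U)$. Because the idle spins sum out separately, $w$ is multiplicative over the components of $G[U]$, and it is computable by a sum over the spins on $U$.

Let $v$ have degree $k>\Delta$. Replacing a non-idle spin at $v$ by the spin $\Delta+1$ multiplies the weight of a configuration by $\Xi^{k-\Delta}$ and by $k+1$ factors that are bounded below independently of $\Xi$. The number of non-idle spins does not depend on $\Xi$ either. So there is a computable integer $C_5$, independent of $\Xi$, with
\[
w(U)\le C_5^k\,\Xi^{\Delta-k}\,w(U\setminus\{v\})\qquad(v\in U).
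\]
Take $\Xi=(200C_5)^{\Delta+1}$. Since $k-\Delta\ge k/(\Delta+1)$, the coefficient is at most $200^{-k}$.

Suppose $\cM$ does not halt. If all vertices of $U$ have degree at most $\Delta$, then (\ref{negative}), (\ref{lambda}) and (\ref{tropical}) give $w(U)\le(q_0C_4/\Lambda)^{|U|}\le200^{-\Delta|U|}$. Removing the vertices of larger degree one at a time, we obtain
\begin{equation}\label{small}
w(U)\le200^{-\vol U}\qquad\text{for all }U\subset V.
\end{equation}
Part 2 of Proposition \ref{cluster} now supplies the FPTAS.

\medskip\noindent{\it Step 4. Hardness.}
Suppose $\cM$ halts. Fix a graph $G_0$ as in part 2 of Proposition \ref{scores}, with $N_0\ge L$ vertices. Choose in it a maximal set of \emph{centers} at pairwise distances greater than $2L$. There are at least $N_0(\Delta+1)^{-2L}$ of them.

Let $F$ be a cubic graph with $n\ge N_0$ vertices. Take just enough disjoint copies of $G_0$ to assign to each vertex $f$ of $F$ its own center $x$. Choose an edge $xy$ at this center and replace it by the two edges $xf$ and $fy$. The resulting simple graph $G$, which contains $F$, has at most $C_3n$ vertices. The vertices of $F$ have degree five, and the others keep their degrees. In particular all labelings are tame.

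Define a reference labeling by keeping the labels of $G_0$ on the copies and using $\oplus$ on $F$. Let $\phi_v^*$ be its values of $\phi_v$. Then $\phi^*_v=1$, except at the vertices $f,x,y$ and the common neighbors of $x$ and $y$ in their copy. There are at most $\Delta+2$ exceptions for each $f$. They lie in the set $B_f$ consisting of $f$ and the ball of radius $L$ about $x$ in $G_0$. The sets $B_f$ are disjoint, are connected in $G$, and have at least $L$ vertices each.

We claim that $\Phi$ has a maximizer with no idle vertices. Take any labeling and give the vertices of $I$ their reference labels. Since $\phi_v$ depends only on the labels in $N[v]$, and at most $2|\partial I|$ vertices are ends of edges of $\partial I$, the change in $\Phi$ is at least
\[
\sum_{v\in I}\phi^*_v+(P-4C_2)|\partial I| .
\]
A set $B_f\subset I$ contributes at least $L-(\Delta+2)(C_2+1)=0$ to the sum. A set $B_f$ that meets both $I$ and its complement contributes at least $-(\Delta+2)C_2$, and it contains an edge of $\partial I$, which compensates for this loss. Vertices of $I$ outside all $B_f$ contribute one each. The claim follows.

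In such a maximizer $d(\ell_v)=\deg v$ for all $v$. Otherwise, giving $v$ its reference label would gain at least $C$ and lose at most $2(\Delta+1)C_1<C$. Hence $F$ carries cut labels and the copies carry labels from $\cL$. For these labelings $\Phi$ separates into a term for each copy and a term for $F$, so that
\[
\max\Phi=\Phi_0-n-2\bigl(|E(F)|-{\rm maxcut}(F)\bigr).
\]
Here $\Phi_0$ is computable in polynomial time by exhaustive search in each copy, because $G_0$ is fixed. By (\ref{tropical}), $Z/Z_1$ is within a factor $(q_0C_4)^{|V|}$ of $\Lambda^{\max\Phi}$. By (\ref{lambda}), an estimate of $Z$ within a factor $3^{|V|}$ therefore determines $\max\Phi$ within $\epsilon_0n$, and ${\rm maxcut}(F)$ within $\epsilon_0n/2$. This is NP-hard. \qed

\noindent{\it Proof of Proposition \ref{scores}:} Take the test of Theorem \ref{tests} and add to $S$ one generator that does not occur in $K$. The conclusion for a non-halting machine is unchanged. For a halting machine, take one orbit $X$ on which all points pass, and let the new generator act on $X\times\mathbb Z/n\mathbb Z$ by a cyclic shift of the second coordinate. This gives arbitrarily large transitive actions in which all points pass.

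\medskip\noindent{\it The labels.}
Let $B$ be a ball in the free group, centered at the identity $1$, of radius $r\ge1$ and containing $K$. Let $\kappa$ be the size of the ball of radius $2r$, and call $1,\ldots,\kappa$ colors. A \emph{type} is a map $t$ from $B$ to the colors. It is meant to record the color of $wx$ for each $w\in B$. The color of $t$ is $t(1)$, and $N(t)=t(B)\setminus\{t(1)\}$. We say that $t$ \emph{agrees with} $t'$ if
\[
t'(s)=t(sw)\quad\text{whenever }s\in S^{\pm1},\ \ w,sw\in B\ \text{ and }\ t(w)=t'(1).
\]
Let $T(t)$ be the set of two-element subsets of $N(t)$ of the form $\{t(w),t(sw)\}$, with $s\in S^{\pm1}$ and $w,sw\in B$. The \emph{main} labels are the types $t$ that agree with themselves, have $N(t)\ne\emptyset$, and satisfy $\{w\in K:t(w)=t(1)\}\in{\cal D}$.

Number the pairs of distinct colors $e=1,\ldots,h$, and put $m_e=\kappa\bigl((h+1)^{h+1}+(h+1)^e\bigr)$. For any set $Q$ of pairs and any nonnegative integers $n_e$,
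\begin{equation}\label{knapsack}
\sum_en_em_e=\sum_{e\in Q}m_e\quad\Longrightarrow\quad n_e={\bf 1}\{e\in Q\}\ \text{ for all }e.
\end{equation}
Indeed, $(h+1)^{h+1}>h(h+1)^h$ forces $\sum n_e=|Q|\le h$, and then the $n_e$ are digits in base $h+1$.

The \emph{auxiliary} labels are the pairs $(e,i)$ with $1\le i\le m_e$. Put
\[
d(e,i)=m_e+1,\qquad d(t)=|N(t)|+\sum_{j\in N(t)}m_{\{t(1),j\}},
\]
and let $\Delta$ be the largest of these numbers. All of them are at least six. The following edges are \emph{allowed}:
\begin{itemize}
\item between $(e,i)$ and $(e,i')$ with $i\ne i'$;
\item between $(e,i)$ and a main label whose color belongs to $e$;
\item between two main labels of different colors, each agreeing with the other.
\end{itemize}

\noindent{\it The score.}
In a labeled graph of maximum degree at most $\Delta$, define four integers at each vertex.
\begin{itemize}
\item $f_3(v)$ is ${\bf 1}\{\deg v\ne d(\ell_v)\}$ plus the number of edges at $v$ that are not allowed.
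\item For auxiliary $v$, $f_2(v)$ is $\binom{d(\ell_v)}2$ minus the number of triangles at $v$ with three distinct labels.
\item For main $v$ of type $t$, $f_1(v)$ is the number of main neighbors of $v$ minus $|N(t)|$.
\item For main $v$ of type $t$, $f_0(v)$ is $|T(t)|$ minus the number of triangles $vyz$ in which $y,z$ are main and their pair of colors belongs to $T(t)$.
\end{itemize}
In all other cases $f_i(v)=0$. Note that $|f_i(v)|\le\Delta^2$. Set $R=6(\Delta+1)^5$, $M=\lceil8(\Delta+1)^7/\lambda\rceil$, $C_0=MR^3$ and
\[
u_v=1-M\sum_{i=0}^3R^if_i(v)+C_0{\bf 1}\{\deg v\ne d(\ell_v)\}.
\]
The two indicators cancel, so $u_v$ has the form (\ref{score}).

\medskip\noindent{\it The halting case.}
Take a large transitive action in which all points pass. Color its points greedily so that distinct points at word distance at most $2r$ have different colors. Let $t_x(w)$ be the color of $wx$. For $w,w'\in B$ we then have $t_x(w)=t_x(w')$ exactly when $wx=w'x$, so $t_x$ is a main label. Join $x$ to each point $wx\ne x$ with $w\in B$. For each such edge, with color pair $e$, add $m_e$ new vertices labeled $(e,1),\ldots,(e,m_e)$ that form a clique with its two ends. The resulting graph is connected and all $f_i$ vanish on it. This proves part 2.

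\medskip\noindent{\it The local structure.}
We claim that in any labeled graph, $f_i(v)\ge0$ whenever all $f_j$ with $j>i$ vanish on $N[v]$. This is clear for $i=3$ and $i=2$.

Suppose that $y$ is auxiliary, with label $(e,i)$, that $f_2(y)=0$, and that $f_3$ vanishes on $N[y]$. Then $N[y]$ is a clique of size $m_e+2$ with allowed edges. It therefore contains each of the $m_e$ labels $(e,\cdot)$ once, and one main vertex of each color in $e$. Call it a \emph{block}. By the degree condition it is the closed neighborhood of each of its auxiliary vertices.

Now let $v$ be main of type $t$, with $f_3=f_2=0$ on $N[v]$. For each auxiliary neighbor $y$, the clique $N[y]$ lies in $N[v]$, so it is a block. The auxiliary neighbors of $v$ are thus partitioned among blocks, say $n_e$ blocks for the pair $e$. Since $\deg v=d(t)$,
\[
f_1(v)=\sum_{j\in N(t)}m_{\{t(1),j\}}-\sum_en_em_e .
\]
This is a multiple of $\kappa$, and it is at least $-|N(t)|>-\kappa$. Hence $f_1(v)\ge0$. If $f_1(v)=0$, then (\ref{knapsack}) gives one block for each color in $N(t)$. So $v$ has exactly one main neighbor of each of these colors, and no other main neighbors. Each pair in $T(t)$ then accounts for at most one triangle, and $f_0(v)\ge0$. The claim is proved.

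Applying the claim repeatedly, we find for each negative $f_i(v)$ a positive $f_j(v')$ with $j>i$ and $v'$ within distance three of $v$. Charge the term $R^if_i(v)$ to it. A positive term $R^jf_j(v')$ receives charges of total absolute value at most $3(\Delta+1)^3\Delta^2R^{j-1}\le R^j/2$. Therefore ${\cal E}=\sum_{v,i}R^if_i(v)$ is at least half the number of positive terms. Call $v$ a \emph{defect} if some $f_i(v)\ne0$. The number $n_{\rm def}$ of defects satisfies
\begin{equation}\label{defects}
n_{\rm def}\le2(\Delta+1)^3{\cal E}.
\end{equation}

\medskip\noindent{\it The non-halting case.}
Let $X$ be the set of main vertices. If $x\in X$ has type $t$ and $N[x]$ contains no defect, define $w*x$, for $w\in B$, to be the unique main vertex of color $t(w)$ in $N[x]$. If there is no defect within distance two of $x$, then
\begin{equation}\label{consistent}
s*(w*x)=(sw)*x\qquad(s\in S^{\pm1},\ \ w,sw\in B).
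\end{equation}
To prove this, let $y=w*x$ and $z=(sw)*x$. The type of $x$ agrees with that of $y$, so $s*y$ and $z$ have the same color. It thus suffices to show that $z\in N[y]$. This is clear if two of $x,y,z$ coincide. Otherwise $\{t(w),t(sw)\}\in T(t)$, and it follows from $f_0(x)=0$.

For $s\in S$, (\ref{consistent}) gives $s^{-1}*(s*x)=x$. So $x\mapsto s*x$ is injective on the main vertices with no defect within distance two. Extend it to a permutation of $X$. These permutations define an action of the free group.

Let $x\in X$ have no defect within distance three. We show by induction on the length of $w$ that $wx=w*x$ for $w\in B$. Both $y=w*x$ and $z=(sw)*x=s*y$ have no defect within distance two. If $s\in S$, then $sy=z$ by definition. If $s^{-1}\in S$, then $s^{-1}z=s^{-1}*(s*y)=y$, and again $sy=z$. This completes the induction. Consequently $wx=x$ exactly when $t(w)=t(1)$, and $x$ passes the test.

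If $\cM$ does not halt, Theorem \ref{tests} now gives $\lambda|X|\le(\Delta+1)^3n_{\rm def}$. An auxiliary vertex with no defect in its closed neighborhood lies in a block, so every vertex is within distance one of a main vertex or a defect. Using (\ref{defects}),
\[
|V|\le(\Delta+1)(|X|+n_{\rm def})\le\frac{2(\Delta+1)^4}{\lambda}\,n_{\rm def}\le\frac{4(\Delta+1)^7}{\lambda}\,{\cal E}.
\]
Thus $M{\cal E}\ge2|V|$, which is part 1. \qed

\section{Application to $H$-colorings}\label{sechcol}

On inputs of bounded degree the estimates of the previous section survive small errors. This lets us replace the weights by a quasirandom graph.

\begin{theorem}\label{hcol}
Given a counter machine $\cM$, one can compute a connected simple graph $H$ and an integer $\Delta$ such that the following holds on graphs $G$ of maximum degree at most $\Delta$. If $\cM$ does not halt, then $\hom(G,H)$ has an FPTAS. If $\cM$ halts, then approximating it within a factor $1.1^{|V|}$ is NP-hard.
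\end{theorem}

\noindent{\bf Proof:} Take $A$ and $\Delta$ from Theorem \ref{spin}. Rescale $A$ to have entries in $(0,1)$, and rescale $Z_1$ accordingly; the ratios $w(U)$ do not change. Let $D$ be the set of spins. Choose a rational $\eta>0$ with
\[
\eta^{1/(2\Delta^2)}\le200^{-2\Delta}\min_{i,j}A(i,j).
\]
For a simple graph $H$ on $D\times\{1,\ldots,N\}$, let $\Theta$ be its adjacency matrix with $A(i,j)$ subtracted from each entry $((i,z),(j,z'))$. If the edges are drawn independently with probabilities $A(i,j)$, then $E[\tr\Theta^4]=O(N^3)$, and $H$ is connected with probability tending to one. An exhaustive search therefore finds $N$ and a connected $H$ with $\tr\Theta^4\le(\eta N)^4$. The operator norm of $\Theta$ is then at most $\eta N$.

Expanding the adjacency matrix on each edge of $G$ gives
\begin{equation}\label{expand}
N^{-|V|}\hom(G,H)=\sum_{\sigma:V\to D}\ \prod_{uv\in E}A(\sigma_u,\sigma_v)\sum_{E'\subset E}y_\sigma(E'),
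\end{equation}
where, for independent uniform $z_v\in\{1,\ldots,N\}$,
\[
y_\sigma(E')=E\prod_{uv\in E'}\frac{\Theta((\sigma_u,z_u),(\sigma_v,z_v))}{A(\sigma_u,\sigma_v)} .
\]
These numbers are multiplicative over the components of $E'$. The graph formed by $E'$ has an induced matching with at least $|E'|/(2\Delta^2)$ edges. Condition on the $z_v$ outside this matching. The expectation of the numerator then factors over the matching edges. Each factor is an average of a block of $\Theta$ against two functions bounded by one, so it is at most $\eta$ in absolute value. Hence
\[
|y_\sigma(E')|\le200^{-2\Delta|E'|}.
\]
By part 1 of Proposition \ref{cluster}, the inner sum in (\ref{expand}), which is nonnegative, lies between $e^{-|V|}$ and $e^{|V|}$. So $N^{-|V|}\hom(G,H)$ is within a factor $e^{|V|}$ of $Z_A(G)$. Since $1.1e<3$, the hardness claim follows from Theorem \ref{spin}.

Suppose $\cM$ does not halt, and remove isolated vertices. Group the terms $(\sigma,E')$ of (\ref{expand}) by the union $U'$ of the non-idle set $U$ of $\sigma$ and the vertex set of $E'$. Let $w'(U')$ be the sum of a group, divided by $Z_1$. The idle spins outside $U'$ again sum out separately. So $w'$ is multiplicative over the components of $G[U']$, and it is computable by a sum over spins and edges in $U'$. There are at most $4^{\vol U'}$ choices of $(U,E')$, and each has $\vol U+2\Delta|E'|\ge\vol U'$. By (\ref{small}), $|w'(U')|\le50^{-\vol U'}$. Part 2 of Proposition \ref{cluster} gives the FPTAS. \qed

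\section{Conclusions}\label{concl}

Unless ${\rm RP}={\rm NP}$, no algorithm recognizes the counting problems that can be approximated in polynomial time. We proved this for constraint satisfaction problems with binary relations, for spin systems with strictly positive symmetric interactions, and for $H$-colorings of bounded degree graphs. The decidable dichotomies of exact counting therefore have no analogue at this level of generality, and effective classifications must restrict the class of models.

Our constructions let the number of spins grow with the machine, and in Theorems \ref{spin} and \ref{hcol} the degree bound grows as well. We do not know whether these two theorems hold with $\Delta=3$. Nor do they cover unweighted undirected $H$-colorings on inputs of unbounded degree. There, every connected $H$ with a hard exact counting problem is at least as hard to approximate as the number of independent sets in a bipartite graph \cite{GGJ}. We conjecture that no algorithm separates the graphs $H$ that are equivalent to this problem from those that are NP-hard.

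\begin{thebibliography}{99}\small

\bibitem{AK} P. Alimonti and V. Kann, Some APX-completeness results for cubic graphs, \emph{Theoret. Comput. Sci.} 237 (2000).

\bibitem{BT} V. D. Blondel and J. N. Tsitsiklis, The boundedness of all products of a pair of matrices is undecidable, \emph{Systems Control Lett.} 41 (2000).

\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, The Aldous--Lyons conjecture I: Subgroup tests, arXiv:2408.00110.

\bibitem{BCV} L. Bowen, M. Chapman and T. Vidick, The Aldous--Lyons conjecture II: Undecidability, arXiv:2501.00173.

\bibitem{Bul} A. Bulatov, The complexity of the counting constraint satisfaction problem, \emph{J. ACM} 60 (2013).

\bibitem{BDGJJR} A. Bulatov, M. Dyer, L. A. Goldberg, M. Jalsenius, M. Jerrum and D. Richerby, The complexity of weighted and unweighted \#CSP, \emph{J. Comput. System Sci.} 78 (2012).

\bibitem{BG} A. Bulatov and M. Grohe, The complexity of partition functions, \emph{Theoret. Comput. Sci.} 348 (2005).

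\bibitem{Chen} X. Chen, M. Dyer, L. A. Goldberg, M. Jerrum, P. Lu, C. McQuillan and D. Richerby, The complexity of approximating conservative counting CSPs, \emph{J. Comput. System Sci.} 81 (2015).

\bibitem{DGGJ} M. Dyer, L. A. Goldberg, C. Greenhill and M. Jerrum, The relative complexity of approximate counting problems, \emph{Algorithmica} 38 (2004).

\bibitem{DGJ} M. Dyer, L. A. Goldberg and M. Jerrum, An approximation trichotomy for Boolean \#CSP, \emph{J. Comput. System Sci.} 76 (2010).

\bibitem{DG} M. Dyer and C. Greenhill, The complexity of counting graph homomorphisms, \emph{Random Structures Algorithms} 17 (2000).

\bibitem{DR} M. Dyer and D. Richerby, An effective dichotomy for the counting constraint satisfaction problem, \emph{SIAM J. Comput.} 42 (2013).

\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

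\bibitem{GGJ} A. Galanis, L. A. Goldberg and M. Jerrum, Approximately counting $H$-colorings is \#BIS-hard, \emph{SIAM J. Comput.} 45 (2016).

\bibitem{GGJlist} A. Galanis, L. A. Goldberg and M. Jerrum, A complexity trichotomy for approximately counting list $H$-colorings, \emph{ACM Trans. Comput. Theory} 9 (2017).

\bibitem{GGS} A. Galanis, L. A. Goldberg and J. Stewart, Fast mixing via polymers for random graphs with unbounded degree, \emph{Inform. and Comput.} 285 (2022).

\bibitem{GSV} A. Galanis, D. \v{S}tefankovi\v{c} and E. Vigoda, Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region, \emph{J. ACM} 62 (2015).

\bibitem{Gam} D. Gamarnik, Computing stationary probability distributions and large deviation rates for constrained random walks. The undecidability results, arXiv preprint, 2002.

\bibitem{GJS} M. R. Garey, D. S. Johnson and L. Stockmeyer, Some simplified NP-complete graph problems, \emph{Theoret. Comput. Sci.} 1 (1976).

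\bibitem{HPR} T. Helmuth, W. Perkins and G. Regts, Algorithmic Pirogov--Sinai theory, \emph{Probab. Theory Related Fields} 176 (2020).

\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, ${\rm MIP}^*={\rm RE}$, arXiv:2001.04383.

\bibitem{Kelk} S. Kelk, \emph{On the relative complexity of approximately counting $H$-colourings}, PhD thesis, University of Warwick, 2003.

\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, \emph{Comm. Math. Phys.} 103 (1986).

\bibitem{Lar} A. Larrauri, Ineffectiveness for search and undecidability of PCSP meta-problems, arXiv preprint, 2025.

\bibitem{LLY} L. Li, P. Lu and Y. Yin, Correlation decay up to uniqueness in spin systems, \emph{Proc. SODA}, 2013.

\bibitem{Min} M. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem{Sly} A. Sly, Computational transition at the uniqueness threshold, \emph{Proc. FOCS}, 2010.

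\bibitem{SS} A. Sly and N. Sun, Counting in two-spin models on $d$-regular graphs, \emph{Ann. Probab.} 42 (2014).

\bibitem{Tur} P. Turakainen, Generalized automata and stochastic languages, \emph{Proc. Amer. Math. Soc.} 21 (1969).

\bibitem{Weitz} D. Weitz, Counting independent sets up to the tree threshold, \emph{Proc. STOC}, 2006.

\end{thebibliography}

\end{document}
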